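# Cuspidal cohomology of GL_n(ℤ) for all large n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that GL_n(ℤ) has nonzero cuspidal cohomology with trivial coefficients for every sufficiently large n, as expected by Boxer, Calegari and Gee. Its dimension is at least n^{(1/4+o(1))n²}. More generally, we prove an asymptotic formula for the number of self-dual cuspidal representations of GL_n of level one and given regular weight over a totally real field. The error term is uniform in the rank, the field and the weight.

## 1. Introduction

### 1.1. Previous results

Bhagwat and Raghuram [BR, §1.1] pose the problem of classifying the quadruples (F, n, μ, K_f) for which GL_n over the number field F has nonzero cuspidal cohomology of weight μ and level K_f. They study the weaker problem in which K_f may be shrunk at will. The weaker problem is solved in many cases in [Cl1], [BLS], [BR] and [DR]; the last of these covers every field that is Galois over its maximal totally real subfield. These results do not control the level.

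Level one is the hardest case, since nonvanishing there implies nonvanishing at every level. The following was known.

* H^•_cusp(GL_n(ℤ), ℂ) = 0 for 1 < n < 27 (Fermigier [Fe], Miller [Mi]).
* Boxer, Calegari and Gee [BCG] found the first nonzero classes, for n = 79, 105, 106 and some further individual values. They did not obtain infinitely many n. They expect nonvanishing for all large n, but write that they "do not know how to prove this, even conditionally on Langlands functoriality" [BCG, Remark 1.1].
* Self-dual forms of level one over ℚ have been counted exactly in small rank [CR], [Ta], [CT]. There are also asymptotic results for a fixed group as the weight grows, for example [CC] and [Da].

### 1.2. New results

Throughout, r = ⌊n/2⌋, and B_{2i} denotes a Bernoulli number.

**Theorem A.** *Let N_n be the number of self-dual cuspidal automorphic representations of GL_n over ℚ that are unramified at every prime and have the infinitesimal character of the trivial representation. Then*
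$$N_n=2\prod_{i=1}^{r}\frac{|B_{2i}|}{4i}\cdot\bigl(1+O(r^{-r/16})\bigr).$$
*In particular, there is an effectively computable n₀ such that H^•_cusp(GL_n(ℤ), ℂ) ≠ 0 for all n ≥ n₀. For these n and 0 ≤ j ≤ ⌊(n−1)/2⌋,*
$$\dim H^{\lfloor n^2/4\rfloor+j}_{\rm cusp}(\mathrm{GL}_n(\mathbb Z),\mathbb C)\ \ge\ \binom{\lfloor (n-1)/2\rfloor}{j}N_n,\qquad \log N_n=\tfrac14n^2\log n+O(n^2).$$

To state the general theorem, let F be totally real, of degree e, discriminant Δ and root discriminant δ = Δ^{1/e}. *Level one* means unramified at all finite places.

A *weight of size n* is a family S = (S_v)_{v|∞} of sets of n distinct numbers with S_v = −S_v, contained either all in ℤ or all in ½+ℤ. Let w_v = (w_{v,1} > … > w_{v,r}) list the positive elements of S_v. Let η be a level one Hecke character with η² = 1. Write N(S,η) for the number of self-dual cuspidal representations of GL_n(𝔸_F) of level one with central character η and infinitesimal character S_v at each v | ∞.

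We attach a quasi-split group G over F to these data.

| type | S_v lies in | n | G | condition on η |
|---|---|---|---|---|
| B_r | ½+ℤ | 2r | SO_{2r+1} | η = 1 |
| C_r | ℤ | 2r+1 | Sp_{2r} | none |
| D_r | ℤ | 2r | SO_{2r} of discriminant η | η_v = sgn^r for all v ∣ ∞ |

The condition on η is necessary for N(S,η) ≠ 0 (see §5), and we assume it. Call S *semisimple* if n ≥ 2 and the type is not D₁.

Let R be the root system of G and ρ the half-sum of its positive roots. Then λ_v = w_v − ρ is dominant and integral. Call S *even* if it has type B, or if ∑_v∑_i λ_{v,i} is even. Put
$$Q(S)=\Delta^{\dim G/2}\prod_{v\mid\infty}\prod_{\alpha\in R^+}\frac{\langle w_v,\alpha^\vee\rangle}{2\pi}.$$
For semisimple S, define the *mass*
$$\mathfrak m(S,\eta)=\kappa\,Z_G\,(2\pi)^{-re}\,Q(S),$$
where

* κ = 2 and Z_G = ∏_{i=1}^r ζ_F(2i) in types B and C;
* κ = 2^{e+1} and Z_G = L(r,η)∏_{i=1}^{r−1} ζ_F(2i) in type D.

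Finally, put H(S) = ∏_v h(w_v), where h(w) = w₁, except that h(w) = w₁ − w₂ in type D₂.

**Theorem B.** *There is an absolute, effectively computable constant C with the following property. Let F be any totally real field and S any semisimple weight. If S is not even, then N(S,η) = 0. If S is even, then*
$$\left|\frac{N(S,\eta)}{\mathfrak m(S,\eta)}-1\right|\ \le\ C^{e}\,(r\delta)^{-re/16}\,H(S)^{-1/2}.$$

We apply this to the problem of [BR]. Let n ≥ 2, and let μ = (μ^v) be a dominant integral weight of GL_n over F that is pure of weight zero, meaning μ^v_i + μ^v_{n+1−i} = 0. If n is odd, assume that ∑_v∑_{i≤r} μ^v_i is even. Call such a triple (F, n, μ) *exceptional* if the cuspidal cohomology of weight μ vanishes for at least one compact open level K_f.

**Corollary C.** *There is an effective constant C₀ such that no exceptional triple has nδ ≥ C₀. Among totally real fields of bounded degree, there are only finitely many exceptional triples.*

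So for each totally real field, even n and purity weight zero, the classification problem is settled at all levels outside finitely many pairs (n, μ). Section 7 gives two further consequences, for Siegel modular forms of large genus and for solvable number fields.

We have not computed n₀, and our constants are far from optimal. We prove nothing about representations that are not self-dual.

### 1.3. Method

We follow the framework of Taïbi [Ta], which combines Arthur's L²-Lefschetz formula [Ar1] with the endoscopic classification [Ar2]. The mass is the contribution of the centre. The difficulty is to bound all other terms while the group itself varies. Bannai's theorem on automorphisms of unimodular lattices [Ba] is an estimate in a similar spirit.

Each other term, whether torsion, parabolic or endoscopic, determines a proper root subsystem, obtained by removing d roots. We show that the term saves a factor (rδ)^{de/8} and loses only a factor C^{de}. The main new ingredient is Proposition 3, a bound for orbital integrals of torsion elements that holds in every rank and every residue characteristic.

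Like [BR], we use Arthur's classification. The auxiliary results on which it relies are supplied by [MW], [AGIKMS] and, for the weighted fundamental lemma, the recent preprint [HD].

## 2. Elementary estimates

The letters C, C′ denote absolute effective constants ≥ 1, which may change from line to line. Unless stated otherwise, S is semisimple. Put
$$\mathcal E_C(S)=Q(S)\,H(S)^{-1/2}\max_{r\le d\le 2r^2}\bigl(C(r\delta)^{-1/8}\bigr)^{de}.$$
A factor C′^{re} can be absorbed into 𝓔_C by enlarging C.

For d ≥ r we have (C(rδ)^{−1/8})^d ≤ (rδ)^{−r/16}(Cr^{−1/16})^d. The last factor is bounded for d ≤ 2r², because it is at most 1 once r ≥ C^{16}. Hence
$$\mathcal E_C(S)\le C'^{\,e}(r\delta)^{-re/16}H(S)^{-1/2}Q(S).\tag{2.1}$$
Note also that H(S) ≥ 2^{−e} and C^{−re}Q(S) ≤ 𝔪(S,η) ≤ C^{re}Q(S).

Use the usual coordinates ε₁, …, ε_r, and put ε_{−i} = −ε_i. Call the roots ε_i − ε_j with j ≠ ±i *ordinary*. Call the roots ±ε_i or ±2ε_i *axial*.

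A *partition subsystem* is a subset R′ ⊂ R that is stable under its own reflections and has the following property. For some partition of {±1, …, ±r} stable under negation, an ordinary root ε_i − ε_j lies in R′ exactly when i and j lie in the same part. The root systems of Levi subgroups and of connected centralizers of semisimple elements are examples. Put
$$\Theta(x,R')=\prod_{\alpha\in R^+\setminus R'}|\langle x,\alpha^\vee\rangle|.$$

**Lemma 1.** *Let R′ ≠ R be a partition subsystem, let d = |R∖R′|, and let x be a signed permutation of w_v. Then max(2,r) ≤ d ≤ 2r² and*
$$\Theta(x,R')\ge C^{-d}\,r^{d/8}\,h(w_v)^{1/2}.$$

*Proof.* Every factor of Θ is a positive integer. The 2r numbers x_{±i} = ±x_i are distinct and congruent modulo ℤ. Write d = d₀ + 2m, where d₀ counts the ordinary roots outside R′. The m positive axial roots outside R′ give distinct factors, so their product is at least m! ≥ 3^{−r}r^m.

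Let k be the number of indices outside a largest part. If k = 0 or r = 1, then d₀ = 0. In this case d = 2r, since for r ≥ 2 the ordinary reflections permute the axial roots transitively.

Suppose k > 0 and r ≥ 2. By symmetry of the partition, k ≥ 2. There are 2d₀ ordered pairs (i,j) in different parts with j ≠ −i. Each i has at least k−1 such partners, so
$$d_0\ge r(k-1)\ge rk/2\ge r.$$
Each such pair has a member outside the chosen largest part. So at most 2k·(r/4) ≤ d₀ of the pairs satisfy |x_i − x_j| ≤ r/8. Thus at least half of the d₀/2 ordinary factors exceed r/8. In all cases we obtain
$$\Theta(x,R')\ge C^{-d}r^{d/4}.$$

It remains to find one factor that is at least ⅔h(w_v), since the lemma then follows by taking a geometric mean. In type D₂ any factor will do. Otherwise, renumber so that |x₁| = w_{v,1}.

If R∖R′ contains an axial root proportional to ε₁, use that root. This covers the cases k = 0 and r = 1.

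If some j lies neither in the part of 1 nor in the part of −1, then ε₁ − ε_j and ε₁ + ε_j lie outside R′. Their sum is 2ε₁, so one of them will do.

In the remaining case there are exactly two parts, P ∋ 1 and −P. Reflection in ε₁ does not preserve R′, so types B and C have already been treated. In type D_r with r ≥ 3, choose distinct i, j ∈ P∖{1}. Then
$$2\varepsilon_1=(\varepsilon_1+\varepsilon_i)-(\varepsilon_i+\varepsilon_j)+(\varepsilon_j+\varepsilon_1),$$
and all three roots lie outside R′. ∎

We use Lemma 1 in the following form. If the R′_v are partition subsystems with |R∖R′_v| = d > 0, and each x_v is a signed permutation of w_v, then
$$C^{de}\,\Delta^{-d/8}\,Q(S)\prod_{v\mid\infty}\Theta(x_v,R'_v)^{-1}\le \mathcal E_{C'}(S).\tag{2.2}$$

**Lemma 2.**

(a) *F has at most C^eΔ^{5/8} quadratic characters unramified outside 2∞.*

(b) *If χ is the character of a quadratic extension E′/F′ of number fields, then L(1,χ) ≤ C^{[F′:ℚ]}|Δ_{E′}|^{1/32}.*

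(c) *At most C^{re} monic polynomials over F of degree ≤ 2r+1 have only roots of unity as roots.*

*Proof.* (a) By Minkowski's bound, every ideal class contains an ideal of norm ≤ Δ^{1/2}. Therefore h_F ≤ Δ^{5/8}ζ_F(5/4) ≤ C^eΔ^{5/8}. The restrictions of a quadratic character to the real places and to the units above 2 can be chosen in at most 8^e ways.

(b) This follows from Rademacher's convexity bound [Ra, Theorem 5].

(c) The product ∏_m(1 − z^{φ(m)})^{−1} converges at z = ½. So at most C·2^b products of cyclotomic polynomials have degree b, and each of them has at most 2^b monic divisors. Now take norms from F to ℚ. ∎

## 3. Orbital integrals of torsion elements

Let U be the standard representation of G. Define G over O_F by the standard lattice in U. In type D this is the sum of r−1 hyperbolic planes and the maximal order of the quadratic algebra of η, with its norm form. Every K_v = G(O_v) is then hyperspecial. Put K = ∏K_v.

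**Measures.** The form β(X,Y) = tr(XY | U) is nondegenerate on the Lie algebra of G and on that of every semisimple centralizer. On an F_v-space with such a form, give the lattice (or parallelepiped) spanned by a basis (X_i) the volume |det β(X_i,X_j)|_v^{1/2}. This defines measures on these groups and on their quotients, compatible with inner twisting. We call them *β-measures*.

Let γ ∈ G(F) have finite order and connected centralizer I. Put
$$d=\dim G/I,\qquad D(\gamma)=\prod_{\alpha(\gamma)\ne1}(1-\alpha(\gamma))\in O_F.$$
For a prime p, let d_p be the number of roots α such that α(γ) ≠ 1 has p-power order. Then
$$\sum_p d_p\le d,\qquad 1\le |N_{F/\mathbb Q}D(\gamma)|\le 2^{de}.\tag{3.1}$$
Let χ_I be the Galois representation on the complexified group of geometric characters of I. For a finite place v, put
$$\Omega_v=\operatorname{vol}\{gI\in (G/I)(F_v):\ g\gamma g^{-1}\in K_v\}.$$
This bounds the sum of the orbital integrals of 1_{K_v} over the conjugacy classes in the local stable class of γ.

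**Proposition 3.** *If v has residue field 𝔽_q of characteristic p, then*
$$L_v(1,\chi_I)^{-1}\,\Omega_v\ \le\ (1-q^{-2})^{-2r}\;C^{d_p}\;|D(\gamma)|_v^{-1}.$$
*If d_p = 0 and Ω_v ≠ 0, then χ_I is unramified at v.*

*Proof.* Write k = F_v and 𝔬 = O_v, and let 𝓛 ⊂ U⊗k be the standard lattice. We may assume Ω_v ≠ 0. After changing the base point of G/I, we may assume γ ∈ K_v.

*Step 1: descent.* Let s be the prime-to-p part of γ. It is a power of γ. Let J ⊃ I be its connected centralizer, so that dim J/I = d_p.

Since the order of s is invertible in 𝔬, its centralizer scheme is smooth with reductive identity component [CGP, A.8.10, A.8.12]. In particular J is unramified, which proves the last assertion. Averaging over s shows that the integral Lie algebra 𝔧(𝔬) is an orthogonal direct summand of 𝔤(𝔬).

The points gJ ∈ (G/J)(k) with gsg^{−1} ∈ K_v form a single K_v-orbit. Indeed, stable conjugates of s in K_v are K_v-conjugate to s [Ko, Proposition 7.1]. If the centralizer of s is disconnected, then G is orthogonal, p is odd, and both 1 and −1 are eigenvalues of s. The two eigenlattices are unimodular, so a product of two reflections gives an element of K_v in the other component.

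The form β is integral on the complement of 𝔧(𝔬). So this orbit has volume at most
$$\frac{q^{-\dim G}|G(\mathbb F_q)|}{q^{-\dim J}|J(\mathbb F_q)|}\le(1-q^{-2})^{-2r}L_v(1,\chi_J).$$
The inequality is Steinberg's order formula, in which the invariants of degree one give the L-factor. Moreover χ_J ⊂ χ_I has codimension at most d_p, so L_v(1,χ_J) ≤ 2^{d_p}L_v(1,χ_I).

By Fubini's theorem for G/I → G/J, it remains to show that
$$\Omega':=\operatorname{vol}\{jI\in(J/I)(k): j\gamma j^{-1}\in K_v\}\le C^{d_p}|D(\gamma)|_v^{-1}.$$
If d_p = 0, then Ω′ = 1. Assume d_p > 0.

*Step 2: reduction to a degree.* Let Y ⊂ End(U) be the geometric J-conjugacy class of γ. It is a smooth closed variety of dimension d_p. The map J/I → Y is étale of degree at most 2. Let ν be the measure on Y(k) that gives volume 1 to T_xY ∩ End(𝓛) in each tangent space.

Let x ∈ Y(k) ∩ K_v. The tangent space of J/I at a point above x is identified with 𝔭_x = (1 − Ad x)𝔧, the orthogonal complement of the centralizer of x in 𝔧. The differential of J/I → Y is
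$$X\mapsto\bigl((1-\operatorname{Ad}x)X\bigr)x.$$
The determinant of 1 − Ad x on 𝔭_x has absolute value |D(γ)|_v, because the other factors of D(γ) are units. The lattice 𝔭_x ∩ End(𝓛) has β-volume at most 1, and x ∈ GL(𝓛). Hence
$$\Omega'\le 2\,|D(\gamma)|_v^{-1}\,\nu\bigl(Y(k)\cap \operatorname{End}\mathcal L\bigr).$$

Let b bound the number of isolated points in the intersection of Y with any affine subspace. We claim that ν(Y(k) ∩ End 𝓛) ≤ 4b. Bounds of this kind go back to Serre and Oesterlé [Oe].

Choose a Haar-random linear map pr: End(𝓛) → 𝔬^{d_p}. For fixed x, it maps T_xY ∩ End(𝓛) isomorphically onto 𝔬^{d_p} with probability ∏_{i=1}^{d_p}(1 − q^{−i}) > ¼. For fixed pr, consider the set of x where this happens. On this set pr is locally measure preserving and at most b-to-one, so the set has measure at most b. Averaging over pr proves the claim.

*Step 3: we may take b = C^{d_p}.* Work over an algebraic closure k̄. For each eigenspace U′ of s, choose an eigenvalue ζ of γ on U′ of maximal multiplicity. Let c(U′) be the codimension of its eigenspace in U′. Let T be the invertible diagonal matrix of size c(U′) whose entries are the remaining eigenvalues minus ζ.

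An endomorphism of U′ is conjugate to γ|_{U′} if and only if it has the form
$$\zeta+yz,\qquad y:\bar k^{\,c(U')}\to U',\quad z:U'\to\bar k^{\,c(U')},\quad zy=T.$$
Indeed, zy = T gives U′ = im y ⊕ ker z, and yz acts as T on the first summand and as 0 on the second.

Let Y′ be the set of isometries of U that preserve each U′ and are conjugate to γ on each U′. It is a finite disjoint union of closed J-classes, one of which is Y. The intersection of Y′ with an affine subspace is the image of a variety cut out by equations of degree ≤ 4 in the
$$u=2\sum_{U'}c(U')\dim U'$$
entries of the matrices y and z. By Bézout's inequality [HS, Proposition 2.3], this variety has at most 4^u irreducible components. So we may take b = 4^u.

To bound u, index the eigenvalues t_i of γ by i ∈ {±1, …, ±r}, together with i = 0 if dim U is odd, so that t_{−i} = t_i^{−1} and t₀ = 1. By maximality of the multiplicity of ζ, the number u/2 is at most the number of ordered pairs (i,j) belonging to the same U′ with t_i ≠ t_j.

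The pairs with j ≠ −i give roots counted by d_p, each root at most twice. So there are at most 2d_p of them.

A pair (i,−i) can occur only when s acts on U′ by ±1. If dim U′ ≥ 3, choose j ≠ ±i belonging to U′. Since t_i² ≠ 1, one of (i,j) and (i,−j) is a pair of the first kind. So these spaces contribute at most 2d_p further pairs. The spaces with dim U′ ≤ 2 contribute at most 4.

Thus u ≤ 8d_p + 8, which completes the proof. ∎

## 4. The geometric side

In types B and C, let Λ consist of the single weight λ = (λ_v). In type D, let Λ consist of the 2^e weights obtained from λ by changing the signs of the last coordinates λ_{v,r}. For λ ∈ Λ, let V_λ be the corresponding irreducible representation, and put
$$\mathrm{EP}(\lambda)=\sum_\sigma m_{\rm disc}(\sigma)\,\dim\sigma_f^K\;\sum_i(-1)^i\dim H^i(\mathfrak g,K_\infty;\sigma_\infty\otimes V_\lambda^\vee).$$
Here σ runs over the discrete automorphic spectrum of G, and K_∞ is a maximal compact subgroup of G(F_∞). The condition on η ensures that G(F_∞) has discrete series.

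Apply Arthur's formula [Ar1, Theorem 6.1] to Res_{F/ℚ}G; see also [GKM] and [Ta, §3]. It gives
$$\mathrm{EP}(\lambda)=\sum_M c_M\sum_\gamma a^M(\gamma)\,\Phi_M(\gamma,\lambda),\qquad |c_M|\le1,\quad c_G=1.\tag{4.1}$$
Here M runs over the conjugacy classes of Levi subgroups that have a real maximal torus which is compact modulo the ℚ-split centre. The element γ runs over the semisimple ℝ-elliptic classes of M(F).

For M = G we have Φ_G(γ,λ) = tr(γ | V_λ) and
$$a^G(\gamma)=\pm\frac{\mathsf n(I)}{\iota(\gamma)}\cdot\frac{\operatorname{vol}(I(F)\backslash I(\mathbb A))}{\operatorname{vol}(I_c)\operatorname{vol}(K)}\int_{G(\mathbb A_f)/I(\mathbb A_f)}1_K(g\gamma g^{-1})\,dg .$$
In this formula ι(γ) ≥ 1, the group I_c is the compact inner form of I(F_∞), and 𝗇(I) ≤ 2^{re} is the size of a discrete series packet of I(F_∞). For general M, the coefficient a^M is the analogous one for M and K ∩ M, with volumes taken modulo the split centre. It is multiplicative in direct products.

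For central γ, the Siegel mass formula [Gr] gives
$$a^G(\gamma)\dim V_\lambda=\epsilon\,\mathsf n(G)\,\tau(G)\,Z_G\,(2\pi)^{-re}Q(S).\tag{4.2}$$
Here ϵ = (−1)^{½dim G(F_∞)/K_∞}, and τ is the Tamagawa number. To see this form of the formula, let d_i be the degrees of the Weyl group W. For the Tamagawa measure,
$$\bigl(\operatorname{vol}G_c\cdot\operatorname{vol}K\bigr)^{-1}=\Delta^{\dim G/2}Z_G\prod_i\Bigl(\frac{(d_i-1)!}{(2\pi)^{d_i}}\Bigr)^e.$$
Now use ∑d_i = |R⁺| + r, the identity ∏(d_i−1)! = ∏_{α>0}⟨ρ,α^∨⟩, and Weyl's dimension formula.

**Proposition 4.** *The sum of |a^G(γ) tr(γ | V_λ)| over the noncentral classes γ is at most 𝓔_C(S).*

*Proof.* A contributing γ is compact at every place, so it has finite order by Kronecker's theorem.

*There are at most C^{re}Δ^{5/8} contributing stable classes.* A characteristic polynomial determines at most two geometric classes. So Lemma 2(c) leaves at most C^{re} geometric classes.

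A geometric class is a single stable class unless the centralizer is disconnected. In that case G is orthogonal, and the components are distinguished by the determinant on the (−1)-eigenspace U₋ of γ. The stable class of a rational element γ′ = gγg^{−1} is then determined by the quadratic Galois character
$$\omega(\sigma)=\det\bigl(g^{-1}\sigma(g)\mid U_-\bigr).$$
Suppose γ and γ′ both contribute, and let v lie above an odd prime p. We may replace U₋ by the (−1)-eigenspace of the prime-to-p part s of γ, because the additional eigenspaces of γ occur in dual pairs. So ω_v is the character attached to the ratio of the discriminants of the (−1)-eigenspaces of s and gsg^{−1}. Both spaces contain unimodular lattices, so ω_v is unramified. The count now follows from Lemma 2(a).

*The contribution of one stable class.* The group I is a product of at most r nontrivial factors, each a symplectic group, a special orthogonal group, or a restriction of scalars of a unitary group. Hence τ(I) ≤ 2^r, and H¹(F,I) satisfies the Hasse principle. The rational classes in the stable class therefore inject into the product of the sets of local classes. At a real place there are at most 2^r local classes, since they all come from H¹ of a compact maximal torus [Ko, §10].

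By the product formula, the Tamagawa measure of I is the product of the β-measures multiplied by Δ^{−dim I/2}L(1,χ_I)^{−1}, with convergence factors L_v(1,χ_I). Comparing with (4.2), we see that the stable class contributes at most
$$C^{re}Q(S)\,\Delta^{-d/2}\,L(1,\chi_I)\prod_{v\nmid\infty}\frac{\Omega_v}{L_v(1,\chi_I)}\ \prod_{v\mid\infty}\operatorname{vol}(G_{c,v}/I_{c,v})\frac{|\operatorname{tr}(\gamma\mid V_{\lambda_v})|}{\dim V_{\lambda_v}}.\tag{4.3}$$
We bound the three factors in turn. Recall that d ≥ r by Lemma 1.

*Finite places.* At most e places lie above each prime. By Proposition 3 and (3.1), the product over finite places is at most ζ_F(2)^{2r}C^{de}2^{de} ≤ C′^{de}.

*Real places.* Let R′_v be the root system of I at v, with half-sum ρ′. Let ( , ) be the inner product on weights dual to β, so that (α,α) ≥ ½ for every root α. Macdonald's volume formula [Ma] gives
$$\operatorname{vol}(G_{c,v}/I_{c,v})=(2\pi)^{d/2}\,\frac{\prod_{\alpha\in R_v'^+}(\rho',\alpha)}{\prod_{\alpha\in R^+}(\rho,\alpha)}.$$
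Weyl's character formula at a singular element [CC, Proposition 1.9] gives
$$|\operatorname{tr}(\gamma\mid V_{\lambda_v})|\le|D(\gamma)|_v^{-1/2}\sum_x\ \prod_{\alpha\in R_v'^+}\frac{(x,\alpha)}{(\rho',\alpha)},$$
where x runs over the R′_v-dominant elements of W(λ_v+ρ). There are at most 2^{d/2} such x, since each is determined by its signs on R⁺∖R′_v.

Divide by Weyl's dimension formula. The factor at v in (4.3) is then at most C^d|D(γ)|_v^{−1/2}Θ(x_v,R′_v)^{−1} for some x_v. By (3.1), ∏_{v|∞}|D(γ)|_v ≥ 1. So the product over real places is at most C^{de}∏_vΘ(x_v,R′_v)^{−1}.

*The L-value.* We have L(s,χ_I) = ∏_j L(s,χ_{E_j/F_j}). There is one quadratic extension E_j/F_j for each unitary factor of I, and one for each of the at most two factors SO₂. Put t = ∑[F_j:F], the dimension of the centre of I. The roots outside I occur in opposite pairs and span the rational character space of this centre, so t ≤ d/2.

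For a unitary factor, E_j = F(ζ_j) for an eigenvalue ζ_j ≠ ±1. Put f_j = [E_j:F]. The discriminant of the minimal polynomial of ζ_j shows that |Δ_{E_j}| ≤ Δ^{f_j}2^{f_j²e}. Write ∑f_j = 2t₀, which is the number of distinct eigenvalues other than ±1. Choosing one coordinate for each inverse pair of such eigenvalues shows that 2t₀(t₀−1) ≤ d. Since also t₀ ≤ d/2, we get ∑f_j² ≤ 4t₀² ≤ 4d.

For a factor SO₂, the extension E_j/F is unramified at finite places prime to D(γ), by Proposition 3. Its relative discriminant therefore has norm at most 8^e2^{de}.

Thus ∏|Δ_{E_j}| ≤ Δ^dC^{de}, and Lemma 2(b) gives L(1,χ_I) ≤ C^{de}Δ^{d/32}.

*Conclusion.* Since d ≥ 2, we have Δ^{5/8 − d/2 + d/32} ≤ Δ^{−d/8}. So (4.3), multiplied by the number of stable classes, is bounded by the left side of (2.2). ∎

**Proposition 5.** *The terms with M ≠ G in (4.1) have total absolute value at most 𝓔_C(S).*

*Proof.* If F ≠ ℚ there are no such terms, because the centre of a proper Levi subgroup has larger split rank over ℝ than over ℚ.

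Let F = ℚ. Then G is split, and M = GL₁^a × GL₂^b × G′, where G′ is trivial or semisimple of the same type as G. There are O(r²) such classes M. Let R′ be the root system of M, and put d = |R∖R′|. A contributing γ is compact at all finite places. By the product formula it is also compact at infinity, so it has finite order.

For such γ, the formula for averaged discrete series characters ([Ar1, §4], [GKM, §4]), grouped by cosets of the Weyl group of M, gives
$$|\Phi_M(\gamma,\lambda)|\le\sum_x|c_x|\;|\operatorname{tr}(\gamma\mid V^M_{x-\rho})|.$$
Here x runs over the at most 2^{d/2} elements of W(λ+ρ) that are R′-dominant. Each c_x is zero or a stable discrete series constant c̄_Σ, for a system Σ ⊂ R∖R′ of real roots of rank at most ℓ = a+b.

These constants are functions of a chamber and a regular weight, with the following properties [GKM, §3].

* They equal 1 if Σ is empty.
* If Σ is nonempty, they vanish on at least one chamber.
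* The values on two adjacent chambers add up to twice a constant for the root system of the common wall.

Any chamber is reached from a chamber where the constant vanishes by crossing at most |Σ|/2 walls. By induction on the rank, |c̄_Σ| ≤ |Σ|^{rank Σ}. Since 2ℓ(ℓ−1) ≤ d, we get |c_x| ≤ d^ℓ ≤ C^d.

For fixed x, the sum ∑_γ|a^M(γ) tr(γ | V^M_{x−ρ})| factors according to the factors of M. The groups GL₁ and GL₂ have finitely many torsion classes, so each contributes at most C times the dimension of its representation. The factor G′ contributes at most C^rQ(S′), where S′ ⊂ S is the corresponding weight. This follows from (4.2), Proposition 4 and (2.1), applied to G′. So the sum is at most
$$C^r\prod_{\alpha\in R'^+}\frac{\langle x,\alpha^\vee\rangle}{2\pi}=C^r\,(2\pi)^{d/2}\,Q(S)\,\Theta(x,R')^{-1}.$$
Now apply (2.2). ∎

Put m_G = 1 in types B and C, and m_G = 2 in type D. The product of τ(G) and the order of the centre of G is 2, 2, 4 in types B, C, D. If S is even, the centre of G(F) acts trivially on every V_λ with λ ∈ Λ. So for even S we have proved
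$$\Bigl|\sum_{\lambda\in\Lambda}\mathrm{EP}(\lambda)-\epsilon\,\mathsf n(G)\,m_G\,\mathfrak m(S,\eta)\Bigr|\le\mathcal E_C(S).\tag{4.4}$$

## 5. The spectral side

Consider formal sums ψ = ⊞ π_i[a_i], where π_i is a self-dual cuspidal representation of GL_{m_i}(𝔸_F) of level one and ∑m_ia_i = n. The determinant of ψ is ∏ω_{π_i}^{a_i}. The infinitesimal character of π_i[a_i] at v consists of the numbers
$$t+\tfrac{a_i-1}{2}-j\qquad(0\le j<a_i),$$
where t runs over the infinitesimal character of π_{i,v}.

For any weight S, let P(S,η) be the number of such ψ with infinitesimal character S and determinant η. Write
$$P(S,\eta)=N(S,\eta)+N^\flat(S,\eta),$$
so that N^♭ counts the sums that are not a single cuspidal representation. In type C, twisting by η shows that these numbers do not depend on η, and we take η = 1.

For such a ψ, the infinitesimal character of each π_i is again a weight. By Clozel's purity lemma [Cl2, Lemme 4.9], applied to π_i or to π_i|det|^{1/2}, the parameter of π_{i,v} is a sum of representations induced from (z/z̄)^t with t > 0, together with at most one character of order ≤ 2. Such an induced representation is symplectic if t ∈ ½+ℤ. It is orthogonal with determinant sgn if t ∈ ℤ.

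By [Ar2, Theorems 1.4.1 and 1.4.2], π_i is therefore symplectic if its weight is half-integral, and orthogonal otherwise. It follows that η satisfies the condition in the table, and that ψ is a discrete parameter of G.

We use the following three facts.

**(A1)** [Ar2, Theorem 1.5.2]. The discrete spectrum of G is a sum over discrete parameters ψ. The summand for ψ consists of some members of the packet ⊗_vΠ_{ψ_v}, each taken m_ψ ≤ 2 times. If ψ is cuspidal, all members occur and m_ψ = m_G. In type D, packets consist of orbits under the outer automorphism, and the statement holds for test functions invariant under it at each place. This is why we sum over Λ.

**(A2)** At a finite place v, the sum ∑_{σ∈Π_{ψ_v}} dim σ^{K_v} equals 1 if all cuspidal constituents of ψ are unramified at v. Otherwise it equals 0.

This is in [Ta, §4.1] for split groups over ℚ_p, and the argument applies to every unramified G. Evaluate the character relation [Ar2, Theorem 2.2.1] at s_ψ on 1_{K_v}. One side is the displayed sum. The endoscopic group of s_ψ is unramified. By the ordinary and twisted fundamental lemmas (see [LMW] for small residue characteristics), the other side is a product of twisted traces of unit elements on general linear groups. Each trace has absolute value 1 or 0, according as the representation is spherical or not.

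**(A3)** At a real place v, the members of Π_{ψ_v} have the infinitesimal character of ψ_v [Ta, §4.1]. If this is S_v, then Π_{ψ_v} is an Adams–Johnson packet, without multiplicities ([AMR]; see [Ta, §4.2]). It has at most 2^r members, and the cohomology of each has total dimension at most C^r [VZ]. If ψ is cuspidal, Π_{ψ_v} is the discrete series packet.

By these facts, only the parameters counted by P(S,η) contribute to ∑_λ EP(λ). Each cuspidal one contributes exactly ϵ𝗇(G)m_G. Each other one contributes at most C^{re} in absolute value. Together with (4.4), this gives
$$|N(S,\eta)-\mathfrak m(S,\eta)|\le C^{re}N^\flat(S,\eta)+\mathcal E_C(S)\qquad(S\text{ even}).\tag{5.1}$$

Suppose N(S,η) ≠ 0 in type C or D. The same facts give a discrete automorphic σ with σ_f^K ≠ 0 and nonzero cohomology with coefficients in some V_λ^∨. The element −1 ∈ G(F) acts trivially on σ and on σ_f^K. It therefore acts trivially on σ_∞, and hence on V_λ. So S is even. This proves the first assertion of Theorem B.

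## 6. Proof of Theorem B

We show by induction on n that, for an absolute effective constant A ≥ 1, every weight S of size n over every F satisfies
$$P(S,\eta)\le A^{ne}\,\Delta^{1/16}\,Q(S).\tag{6.1}$$

### The weights that are not semisimple

For n = 1 we have P = Q = 1.

In type D₁ we have P = N, and η defines a CM extension E/F with |Δ_E| = Δ². Each π being counted satisfies π ≅ π⊗η. So it is induced from a level one character of E that is trivial on 𝔸_F^× and has one of 2^e infinity types. Two such characters with the same infinity type differ by a character of the cokernel of Cl(F) → Cl(E). This cokernel has order at most 2h_E/h_F [Ws, Theorem 10.3].

The field E has at most 8e² roots of unity. The class number formula and Lemma 2(b) therefore give
$$P\le C^e\Delta^{1/2}L(1,\eta)\le C'^{\,e}\Delta^{1/16}Q(S).$$

### The noncuspidal parameters

**Lemma 6.** *Suppose (6.1) holds with the constant A in all sizes less than n. Then every semisimple S of size n satisfies N^♭(S,η) ≤ A^{ne}𝓔_C(S), with C independent of A.*

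*Proof.* A parameter counted by N^♭ is either a nontrivial sum ψ′ ⊞ ψ″, or of the form π[a] with a ≥ 2.

*Sums.* We have S = S′ ⊔ S″ for weights S′, S″ of smaller size. There are at most 2^{ne} such splittings. By Lemma 2(a) there are at most C^eΔ^{5/8} choices for the determinant of ψ′, and this choice fixes the determinant of ψ″.

At each v, the root systems of S′ and S″ together form a proper partition subsystem R′_v ⊂ R, of type B×B, C×D or D×D. The number d = |R∖R′_v| does not depend on v. By the definition of Q,
$$Q(S')Q(S'')=Q(S)\,\Delta^{-d/2}\prod_v(2\pi)^{d/2}\,\Theta(w_v,R'_v)^{-1}.$$
Apply (6.1) to S′ and S″. The total power of Δ is 5/8 + 1/8 − d/2, which is at most −d/8 because d ≥ 2. Now (2.2) gives the required bound.

*The case π[a].* Write n = ma. The weight T of π is determined by S and a. There are at most n choices of a, and at most C^eΔ^{5/8} central characters.

The set X_v = T_v + (a−1)/2 is contained in S_v. It is disjoint from −X_v = T_v − (a−1)/2, because S_v has no repeated elements. In particular m ≤ r. Partition the nonzero elements of S_v into X_v, −X_v and singletons. This defines a partition subsystem R′_v of type A_{m−1}, with
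$$d=|R|-m(m-1)\ge|R^+|.$$
The group attached to T has dimension at most r + m(m−1) = dim G − d. Its positive coroots, evaluated on its weight, give the differences of distinct pairs of elements of T_v. Their product is therefore at most
$$\prod_{t>t'\ \text{in}\ T_v}(t-t')=\prod_{\alpha\in R_v'^+}\langle w_v,\alpha^\vee\rangle.$$
Hence
$$Q(T)\le Q(S)\,\Delta^{-d/2}\prod_v(2\pi)^{d}\,\Theta(w_v,R'_v)^{-1}.$$
Apply (6.1) to T, and then (2.2). ∎

### The induction

Put 𝔪* = 𝔪(S,η) if S is even, and 𝔪* = 0 otherwise. Under the hypothesis of Lemma 6, (5.1) and the vanishing proved in §5 give
$$|N(S,\eta)-\mathfrak m^*|+N^\flat(S,\eta)\le A^{ne}\,\mathcal E_{C_1}(S),\tag{6.2}$$
with C₁ independent of A. By (2.1), it follows that
$$P(S,\eta)\le\Bigl(C_2^{ne}+A^{ne}\bigl(C_3r^{-r/16}\bigr)^e\Bigr)Q(S),$$
with C₂ and C₃ independent of A.

Choose n₁ so that C₃r^{−r/16} ≤ ½ for all n ≥ n₁. For each n < n₁, the last inequality gives (6.1) in size n after A is enlarged. This happens only finitely many times, and the enlargements do not depend on F or S. Enlarge A once more so that A ≥ 2C₂. For n ≥ n₁, the inequality then gives (6.1) with the same A.

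Thus (6.1) and (6.2) hold for all n with an absolute constant A. Since n ≤ 3r, the factor A^{ne} can be absorbed into 𝓔_C. So can the factor Q(S)/𝔪(S,η) ≤ C^{re}. By (2.1), for even S,
$$|N(S,\eta)-\mathfrak m(S,\eta)|+N^\flat(S,\eta)\le C^e(r\delta)^{-re/16}H(S)^{-1/2}\,\mathfrak m(S,\eta).\tag{6.3}$$
This proves Theorem B. ∎

## 7. Consequences

**Proof of Theorem A.** Take F = ℚ and S = {(n−1)/2, (n−3)/2, …, (1−n)/2}. Then η = 1, the type is B or C, and λ = 0, so S is even. We have
$$\mathfrak m(S,1)=2\prod_{i=1}^r\frac{(2i-1)!\,\zeta(2i)}{(2\pi)^{2i}}=2\prod_{i=1}^r\frac{|B_{2i}|}{4i}.$$
Theorem B gives the asymptotic formula, and Stirling's formula gives the estimate for log N_n. Each representation counted contributes a space of dimension $\binom{\lfloor (n-1)/2\rfloor}{j}$ to the cuspidal cohomology of GL_n(ℤ) in degree ⌊n²/4⌋ + j. See [Cl2, Lemme 3.14] and [BCG, Remark 1.2]. ∎

**Proof of Corollary C.** Put S_v = {μ^v_i + (n+1)/2 − i : 1 ≤ i ≤ n}. This is an even weight of type B or C. A representation counted by N(S,1) is cohomological of weight μ [Cl2, Lemme 3.14]. It has nonzero K_f-fixed vectors for every compact open K_f, since K_f is conjugate into ∏_v GL_n(O_v).

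An exceptional triple therefore has N(S,1) = 0. By Theorem B,
$$(r\delta)^{re/16}H(S)^{1/2}\le C^e.$$
Since H(S) ≥ 2^{−e}, this bounds rδ by an absolute constant. If e is bounded, Hermite's theorem leaves finitely many fields F. The inequality then also bounds every w_{v,1}, and hence μ. ∎

**Corollary D.** *Let k₁ ≥ … ≥ k_g ≥ g+1 be integers with even sum, and put λ = (k_i − g − 1)_i. The space of Siegel cusp forms of weight (k₁, …, k_g) for Sp_{2g}(ℤ) has dimension*
$$2\,\dim V_\lambda\,\prod_{i=1}^g\frac{|B_{2i}|}{4i}\cdot\bigl(1+O(g^{-g/16})\bigr),$$
*with an absolute implied constant.*

*Proof.* The dimension is the multiplicity of a holomorphic discrete series representation in the level one cuspidal spectrum. By [Wa], this equals its multiplicity in the level one discrete spectrum. By (A1)–(A3), that multiplicity lies between N(S,1) and N(S,1) + N^♭(S,1), where S has type C and w_i = k_i − i. Apply (6.3). ∎

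**Corollary E.** *Let E be a number field obtained from ℚ by a tower of cyclic extensions, and let n ≥ n₀. Then GL_n over E has nonzero cuspidal cohomology with trivial coefficients at every level.*

*Proof.* Take a representation π counted by N_n. Base change [AC] preserves level one and the infinitesimal character, so we need only show that it preserves cuspidality.

The ℓ-adic representation ϱ attached to π is unramified outside ℓ and crystalline at ℓ [BLGGT, Theorem 2.1.1]. The component group of the Zariski closure of its image therefore corresponds to an extension of ℚ unramified at all primes. By Minkowski's theorem, the closure is connected. So every coset of every open subgroup of the Galois group has Zariski dense image.

Suppose cuspidality first fails at a cyclic step E″/E′ of prime degree. Then π_{E′} is isomorphic to its twist by a nontrivial character of Gal(E″/E′) [AC, Chapter 3, Theorem 4.2]. By Chebotarev's theorem, tr ϱ vanishes on a coset of an open subgroup. By density it vanishes identically, which contradicts tr ϱ(1) = n. ∎
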